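\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Maintheorem}{Theorem}
\renewcommand{\theMaintheorem}{\Alph{Maintheorem}}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\Z}{\mathcal Z}
\newcommand{\W}{\mathcal W}
\newcommand{\J}{\mathcal J}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Uniformity of polynomial orbits]{Uniformity of polynomial orbits and convergence of multi-dimensional ergodic averages}
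\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a bounded function orthogonal to the Host--Kra factors of a measure preserving system, and let $p$ be a non-constant integer polynomial. We prove that for almost every $x$ all Gowers norms of the sequence $f(T^{p(n)}x)$ tend to zero. This gives the Wiener--Wintner theorem along polynomial times, with nilsequence weights. It also shows that the averages
\[
\frac1{N^2}\sum_{m,n=1}^{N}\psi(m,n)\prod_{j=1}^{l}f_j\big(T_j^{p_j(m+jn)}x\big)
\]
converge almost everywhere, for arbitrary integer polynomials $p_j$ and arbitrary, not necessarily commuting, transformations $T_j$. One null set serves for all nilsequences $\psi$. Ouyang and Wu obtained the case of a single ergodic transformation and $p_j(n)=n$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper a \emph{measure preserving system} (m.p.s.\ for short) $(X,\X,\mu,T)$ consists of a Lebesgue probability space and an invertible measure preserving transformation. Ergodicity is never assumed. We write $[N]=\{1,\dots,N\}$, $e(t)=e^{2\pi it}$, and $\E$ for averages.

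\medskip

Huang, Shao and Ye \cite{HSY} used strictly ergodic models to prove the pointwise convergence of averages along arithmetic progressions, when both the first term and the difference are averaged. By constructing finer models, Ouyang and Wu \cite[Theorem B]{OW} added a weight. They showed that if $T$ is ergodic, the $f_j$ are bounded and $\psi$ is a nilsequence, then
\begin{equation}\label{OWB}
\frac1{N^2}\sum_{m,n=1}^{N}\psi(m,n)\prod_{j=1}^{l}f_j(T^{m+jn}x)
\end{equation}
converges almost everywhere. Following Frantzikinakis and Host \cite{FH}, they also considered a second transformation $S$, which need not commute with $T$, and a non-linear polynomial $P$. For the averages
\begin{equation}\label{OWC}
\frac1{N^2}\sum_{m,n=1}^{N}g(S^{P(m,n)}x)\prod_{j=1}^{l}f_j(T^{m+jn}x)
\end{equation}
their result is convergence in $L^2$ \cite[Theorems C and 4.1]{OW}.

\medskip

There is another approach to averages such as \eqref{OWB}, due to Chu and Frantzikinakis \cite{CF}, in which commutativity plays no role. It rests on the fact that almost every orbit $f(T^nx)$ is the sum of a nilsequence, a uniform sequence and a small error. The same fact underlies the Wiener--Wintner theorem for nilsequences \cite{HK09,EZ}.

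Much less is known about polynomial orbits $f(T^{p(n)}x)$. Their averages converge by Bourgain's theorem \cite{Bou}. Eisner and Krause \cite{EK} inserted the weight $e(n\theta)$, either for one fixed $\theta$ or uniformly over certain restricted sets of $\theta$. Mehlhop and S\l omian \cite{MS} allowed any one fixed polynomial phase, and left open the Wiener--Wintner statement, in which the null set does not depend on the weight. Along the primes a Wiener--Wintner theorem for linear phases was proved recently \cite{FFKLMS}. Our first result treats all polynomial orbits.

\begin{Maintheorem}\label{thm-A}
Let $(X,\X,\mu,T)$ be a m.p.s., let $p\in\ZZ[n]$ be non-constant, and let $f\in L^\infty(\mu)$ satisfy $\E(f|\Z_\infty)=0$. Then for $\mu$-almost every $x$ and every $k\ge1$,
\[
\lim_{N\to\infty}\big\|\,n\mapsto f(T^{p(n)}x)\,\big\|_{U^k[N]}=0 .
\]
\end{Maintheorem}

With Theorem \ref{thm-A} we can put an arbitrary polynomial and a separate transformation into each factor of \eqref{OWB}.

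\begin{Maintheorem}\label{thm-B}
Let $T_1,\dots,T_l$ be invertible measure preserving transformations of $(X,\X,\mu)$, not necessarily commuting. Let $p_1,\dots,p_l\in\ZZ[n]$, and let $f_j\in L^{q_j}(\mu)$, where $1<q_j\le\infty$ and $\sum_j1/q_j<2$. Then there is a set $X_0$ of full measure with the following property. For every $x\in X_0$, every $s\ge1$, all non-zero and pairwise non-proportional linear forms $L_1,\dots,L_l\colon\ZZ^s\to\ZZ$, and every nilsequence $\psi$ on $\ZZ^s$, the averages
\begin{equation}\label{main}
\frac1{N^s}\sum_{\mathbf n\in[N]^s}\psi(\mathbf n)\prod_{j=1}^lf_j\big(T_j^{p_j(L_j(\mathbf n))}x\big)
\end{equation}
converge as $N\to\infty$.
\end{Maintheorem}

The theorem of Ouyang and Wu on \eqref{OWB} is the case $s=2$, $L_j=m+jn$, $p_j(n)=n$, $q_j=\infty$, with $T_1=\dots=T_l$ ergodic. We single out two further cases. The second one upgrades the mean convergence of \eqref{OWC} to pointwise convergence when $P$ is a polynomial in one linear form.

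\begin{Maintheorem}\label{thm-C}
Let $T,S$ be invertible measure preserving transformations of $(X,\X,\mu)$ and let $p\in\ZZ[n]$.
\begin{enumerate}
\item If $f\in L^q(\mu)$ with $q>1$, then for almost every $x$ the averages $\frac1N\sum_{n=1}^N\psi(n)f(T^{p(n)}x)$ converge for all nilsequences $\psi$. In particular they converge for all weights $e(\phi(n))$ with $\phi\in\R[n]$.
\item Let $P(m,n)=p(am+bn)$, where $a,b\in\ZZ$ and $b\ne ja$ for $1\le j\le l$. Then the averages \eqref{OWC} converge almost everywhere for all $g,f_1,\dots,f_l\in L^\infty(\mu)$.
\end{enumerate}
\end{Maintheorem}

The range $q>1$ in (1) is optimal by \cite{BM}. The condition on the linear forms cannot be dropped either, as a construction of Frantzikinakis, Lesigne and Wierdl \cite{FLW} shows.

\begin{Maintheorem}\label{thm-D}
For all non-constant $p_1,p_2\in\ZZ[n]$ there are Bernoulli transformations $T,S$ of one probability space and bounded functions $f,g$ such that
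\[
\frac1{N^2}\sum_{m,n=1}^Nf(T^{p_1(m+n)}x)\,g(S^{p_2(m+n)}x)
\]
diverges at every point and in $L^2$.
\end{Maintheorem}

In particular $P=(m+n)^2$ has to be excluded in \cite[Theorem C]{OW}. The independence hypothesis of \cite[Theorem 4.1]{OW} does exclude it.

We do not settle the pointwise convergence of \eqref{OWC} when $P$ is not a polynomial in one linear form. We also prove nothing about multiple averages in one variable. For those, see \cite{KMPWW} for commuting transformations and polynomials of distinct degrees, and the preprint \cite{OAI} for mixing transformations.

\medskip

Let us describe the proof of Theorem \ref{thm-A}. Let $M_Nf(x)$ be the largest correlation on $[N]$ of $f(T^{p(n)}x)$ with a nilsequence of a given type. When $p(n)=n$ this quantity is subadditive in $N$. For general $p$ we prove an approximate substitute. We first replace the supremum over nilsequences by a maximum over a short list of weights, each of which depends only on the position $T^{p(n)}x$ along the orbit and on a residue class of $n$. This step uses the results of Kravitz--Kuca--Leng \cite{KKL}, Leng--Sah--Sawhney \cite{LSS} and Leng \cite{Leng}. The circle method, with a highly divisible modulus as in \cite{Bou}, then bounds $M_Nf$ by an ergodic average of $M_Kf$ for a much smaller $K$. The error in this bound is summable only along a sparse sequence of scales. At the remaining scales the required modulus would exceed $N$. There we use that the residues of a random integer from an interval, modulo different primes, have limited independence. We show that the relevant maxima are approximately computed by circuits of bounded depth, so that by Braverman's theorem \cite{Bra} limited independence is enough.

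\bigskip

\noindent{\bf Organization of the paper.} Section \ref{s2} collects the results that we quote. In Section \ref{s3} we construct the list of weights, and in Section \ref{s4} we study maxima under limited independence. Theorem \ref{thm-A} is proved in Section \ref{s5}, and Theorems \ref{thm-B} and \ref{thm-C} in Section \ref{s6}. The example for Theorem \ref{thm-D} is given in Section \ref{s7}.

\section{Preliminaries}\label{s2}

We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$ for a constant $C$, and $t_+=\max(t,0)$. For a bounded function $h$ on $\ZZ$ and $j=1,2$ we put
\[
\|h\|_j=\limsup_{Y\to\infty}\big(\E_{y\in[Y]}|h(y)|^j\big)^{1/j}.
\]
Densities of subsets of $\ZZ$ are upper densities in the same sense.

\subsection{Nilsequences and Gowers norms}
We use filtered nilmanifolds $G/\Gamma$, their degree and complexity, and polynomial sequences as in \cite{GT,Leng}. The group $G$ is connected and simply connected, and the Lie algebras of its filtration are denoted by $\mathfrak g_i$. Let $b_0,b_1,\dots$ be any polynomials with $\deg b_i=i$. Then $g\colon\ZZ\to G$ is a polynomial sequence if and only if $\log g(n)=\sum_ib_i(n)X_i$ with $X_i\in\mathfrak g_i$. Polynomial sequences form a group. We regard functions on $G/\Gamma$ as functions on $G$.

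A {\bf nilsequence} on $\ZZ^s$ is a uniform limit of sequences $F(g(\mathbf n))$, where $g\colon\ZZ^s\to G$ is a polynomial sequence and $F$ is Lipschitz on $G/\Gamma$. This class contains the nilsequences of \cite{OW}. It is closed under products and polynomial substitutions. The averages of a nilsequence over $[N]^s$ converge \cite{Lei}.

Put $\Delta_hf(n)=f(n)\overline{f(n+h)}$. For finitely supported $f$ let $\|f\|_{U^k}^{2^k}=\sum_{n,h_1,\dots,h_k}\Delta_{h_1}\cdots\Delta_{h_k}f(n)$. For an interval $I$ let $\|f\|_{U^k(I)}=\|f1_I\|_{U^k}/\|1_I\|_{U^k}$. We use the standard fact that, for $k\ge2$ and $|f|\le1$, if $f$ times the indicator of a progression has $U^k(I)$ norm at least $\delta$, then $\|f\|_{U^k(I)}\gtrsim\delta^{O(1)}$.

\begin{thm}\label{inverse}\cite[Theorem 1.2 and Appendix B]{LSS}
Let $k\ge1$, $0<\delta<1/2$ and $|f|\le1$.
\begin{enumerate}
\item If $\|f\|_{U^{k+1}[N]}\ge\delta$, then $|\E_{n\in[N]}f(n)F(g(n))|\ge1/M$ for some polynomial sequence $g$ and some $1$-bounded function $F$ on a nilmanifold of degree $k$ and dimension at most $(\log(2/\delta))^{O_k(1)}$. The number $M$, the complexity and the Lipschitz norm of $F$ are at most $\exp((\log(2/\delta))^{O_k(1)})$.
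\item Conversely, suppose that $|\E_{n\in[N]}f(n)F(g(n))|\ge\delta$, where the nilmanifold has degree $k$. Then $\|f\|_{U^{k+1}[N]}\gtrsim\delta^{O(1)}$. The constants depend only on the nilmanifold and the Lipschitz norm of $F$.
\end{enumerate}
\end{thm}

For real $f$ on $\ZZ^D$ and finite sets $E_1,\dots,E_t\subset\ZZ^D$, the box norm is given by
\[
\|f\|_{E_1,\dots,E_t}^{2^t}=\sum_{\mathbf x}\E_{h_i^0,h_i^1\in E_i}\prod_{\omega\in\{0,1\}^t}f(\mathbf x+h_1^{\omega_1}+\dots+h_t^{\omega_t}).
\]
We need the following case of the main result of Kravitz, Kuca and Leng.

\begin{thm}\label{KKL}\cite[Theorem 1.6]{KKL}
Let $\mathbf P_0=0$ and $\mathbf P_1,\dots,\mathbf P_l\in\ZZ^D[v]$ have coefficients of size $O(1)$, and let all differences $\mathbf P_i-\mathbf P_j$, $i\neq j$, have degree $d$. Let $f_0,\dots,f_l$ be $1$-bounded and supported on $[Y]^D$, and let $C\delta^{-C}\le N'\lesssim Y^{1/d}$ with $C$ large. If
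\[
\Big|\sum_{\mathbf x}\E_{v\in[N']}\prod_{j=0}^lf_j(\mathbf x+\mathbf P_j(v))\Big|\ge\delta Y^D,
\]
then $\|f_1\|_{E_1,\dots,E_t}^{2^t}\gtrsim\delta^{O(1)}Y^D$. Here $t=O_{d,l}(1)$, and each $E_i$ has the form $\{u\boldsymbol\beta:|u|\le N'^d\}$, where $\boldsymbol\beta$ is the leading coefficient of some $\mathbf P_1-\mathbf P_j$, $j\ne1$.
\end{thm}

\subsection{The Host--Kra factors}
Let $\Z_k$ be the Host--Kra factors of a m.p.s.\ and let $\Z_\infty=\bigvee_k\Z_k$. See \cite{HK05}, and \cite{CFH} for the non-ergodic case. These factors are the same for $T$ and $T^{-1}$. If $f$ is bounded and real and $\E(f|\Z_\infty)=0$, then for every $k$
\begin{equation}\label{linear}
\lim_{N\to\infty}\int\big\|\,n\mapsto f(T^nx)\,\big\|_{U^k[N]}^{2^k}\,d\mu(x)=0 .
\end{equation}
Indeed, the square of the integral is $\lesssim\E_{h\in[-N,N]^k}\big|\int\prod_{\omega\in\{0,1\}^k}T^{\omega\cdot h}f\,d\mu\big|^2$. This tends to a power of the $k$-th Host--Kra seminorm of $f\otimes f$, which is zero.

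\begin{prop}\label{CFH}\cite[Proposition 3.1]{CFH}
Let $f$ be bounded and $\Z_k$-measurable, and let $\delta>0$. There is $\tilde f$ with $\|\tilde f\|_\infty\le\|f\|_\infty$ and $\|f-\tilde f\|_{L^1}\le\delta$ such that $(\tilde f(T^nx))_{n\in\ZZ}$ is a nilsequence for almost every $x$.
\end{prop}

The statement for $n\in\N$ implies the one for $n\in\ZZ$: apply it to the points $T^{-j}x$, and recall that a nilsequence which vanishes on a half-line is zero.

\subsection{Tame objects}\label{tame}
Let $m\ge2$ be a parameter. We call a quantity {\bf tame} if it is at most $\exp(m^{O(1)})$. A nilmanifold $G/\Gamma$ is tame if it has degree $O(1)$, dimension $D\le m^{O(1)}$ and tame complexity. We identify its Lie algebra with $\R^D$ by the Mal'cev basis, and the size of $x\in G$ is $|\log x|$. We put $\Gamma_q=\exp(q\ZZ^D)$. The integer $q$ is always taken divisible enough for $\Gamma_q$ to be a subgroup of $\Gamma$, which costs a tame factor.

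A connected subgroup $L$ is tame if its Lie algebra $\mathfrak l$ is the kernel of a $D\times D$ integer matrix with tame entries. The number of such subgroups is tame. We write $L=L_{(1)}\supset L_{(2)}\supset\cdots$ for the lower central series. A function $\Phi$ on $L$ is tame if it is right invariant under $L\cap\Gamma_q$ for a tame $q$, and if $|\Phi(x)|$ and $|\Phi(\exp(X)x)-\Phi(x)|/|X|$ have a tame bound for $x\in L$, $X\in\mathfrak l\setminus\{0\}$. A tame nilsequence is a sequence $\Phi(g(n))$ with $\Phi$ tame and $g$ polynomial.

We use the following standard facts, which come from Cramer's rule, the Baker--Campbell--Hausdorff formula and Fej\'er approximation. See \cite[Appendix A]{GT}, and \cite[Appendices A and B]{Leng} for the dependence on the dimension.
\begin{itemize}
\item A bounded number of products, intersections, commutators, and passages to subnilmanifolds and quotients preserves tameness.
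\item For tame $L$ and $q$, every element of $L$ is an element of tame size times an element of $L\cap\Gamma_q$.
\item If $\eta\colon V\to\R^t$ is a rational linear map of tame height on a rational subspace of tame height, with $t\le D$, then there is a rational linear map $\rho\colon\R^t\to V$ of tame height with $\eta\rho\eta=\eta$.
\item A tame $L_{(j+1)}$-invariant function $\Phi$ is, up to any prescribed uniform error $1/\text{tame}$, a combination with bounded coefficients of a tame number of its Fourier components along $L_{(j)}$. These are tame, have tame frequency $\xi$, and satisfy $\Phi_\xi(zx)=e(\xi(z))\Phi_\xi(x)$ for $z\in L_{(j)}$.
\end{itemize}

In this language Leng's equidistribution theorem, applied to $L/L_{(j+1)}$, reads as follows.

\begin{thm}\label{leng}\cite[Theorem 4]{Leng}
Let $\Phi_\xi$ be as above, with $\xi\ne0$, and let $g$ be a polynomial sequence in $L$ for a filtration of degree $O(1)$ by tame subgroups. Suppose that $|\E_{n\in[N]}\Phi_\xi(g(n))|\ge1/\text{\rm tame}$ and that $N$ exceeds a suitable tame bound. Then there are at most $D$ horizontal characters $\eta_i\colon L\to\R$ of tame height with the following properties.
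\begin{enumerate}
\item For $a\ge1$, the coefficient of $\binom na$ in $\eta_i(g(n))$ is within $\text{\rm tame}\cdot N^{-a}$ of an integer.
\item If $L'=\bigcap_i\ker\eta_i$, then $\xi$ vanishes on $L'_{(j)}$.
\end{enumerate}
\end{thm}

\subsection{Limited independence}
A probability measure on a finite product of finite sets is {\bf $t$-wise uniform} if its projection to any $t$ or fewer coordinates is uniform.

\begin{thm}\label{brav}\cite{Bra}
Let $A\subset\{0,1\}^n$ be computed by a circuit of depth $h$ and size $M$, with NOT gates and with AND and OR gates of unbounded fan-in. Let $0<\delta<1/2$. If $\lambda$ is $t$-wise uniform with $t\ge(\log(2M/\delta))^{C_h}$, then $|\lambda(A)-2^{-n}|A||\le\delta$.
\end{thm}

\section{A finite list of weights}\label{s3}

In Sections \ref{s3} and \ref{s5} we fix $p\in\ZZ[n]$ of degree $d\ge1$, with leading coefficient $c>0$ and $p(0)=0$. We also fix a filtered nilmanifold $G/\Gamma$ and a Lipschitz function $F\colon G/\Gamma\to[-1,1]$. Implied constants may depend on these data.

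Let $\W$ be the closed convex hull, for pointwise convergence, of the sequences $\pm F(g(n))$, where $g$ runs over all polynomial sequences in $G$. For real functions $f$ on $\ZZ$ and $\Psi$ on $\ZZ^2$, and a real interval $J$, put
\[
M_Nf(y)=\sup_{\psi\in\W}\E_{n\in[N]}\psi(n)f(y+p(n)),\qquad
A_J\Psi(y)=\E_{n\in J\cap\ZZ}\Psi(n,y+p(n)).
\]
The aim of this section is the following proposition.

\begin{prop}\label{list}
Let $f\colon\ZZ\to[-1,1]$ and let $N$ exceed a suitable tame bound. There are a partition $\J$ of $(0,N]$ into a tame number of equal intervals, and a set $\LL$ of a tame number of tuples $(\Psi_J)_{J\in\J}$ of functions $\Psi_J\colon\ZZ^2\to[-1,1]$, such that:
\begin{enumerate}
\item the members of each tuple have a common tame period in the first variable;
\item $\big\|\big(M_Nf-\max_{\LL}\E_{J\in\J}A_J\Psi_J\big)_+\big\|_1\lesssim e^{-m}$;
\item for $K\le\sqrt N$, each $\Psi_J$ satisfies $|A_{(0,K]}\Psi_J|\le M_Kf$ outside a set of density $O(1/K)$.
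\end{enumerate}
\end{prop}

It is important that (3) holds with the same class $\W$ and with constant $1$, since the proposition will be iterated.

\subsection{Approximation by nilsequences}
Let $I=[N^d]$. Fix an integer $C$ with $|p(n)|\le CN^d$ on $[N]$, and let $I^*=I+[-CN^d,CN^d]$. Thus $|I^*|=C_0N^d$ with $C_0=2C+1$. For $h\colon I^*\to\R$ define the seminorm $\|h\|_*=\E_{y\in I}M_Nh(y)$. Clearly $\|h\|_*\le C_0\E_{u\in I^*}|h(u)|$.

\begin{lem}\label{control}
There is $t=O(1)$ such that if $|h|\le1$, $\|h\|_*\ge\delta$ and $N\ge(2/\delta)^{O(1)}$, then $\|h\|_{U^t(I^*)}\gtrsim\delta^{O(1)}$.
\end{lem}

\begin{proof}
Extend $h$ to $\ZZ$ with period $Y=|I^*|$, and let $k-1\geq 1$ be the degree of $G/\Gamma$. By Theorem \ref{inverse}(2) and the positivity of Gowers norms,
\[
\E_{y\in[Y]}\E_{(n,z)}\prod_{\omega\in\{0,1\}^k}h(y+p(n+\omega\cdot z))\ge\delta',\qquad\delta'\gtrsim\delta^{O(1)},
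\]
where $(n,z)\in\ZZ\times\ZZ^k$ runs over the cubes contained in $[N]$. Let $N'$ be a small multiple of $\delta'N$. Translating $(n,z)$ by $v(1,1,2,4,\dots,2^{k-1})$ with $v\in[N']$ changes the average by at most $\delta'/2$. Average over $v$ and fix a suitable $(n,z)$. We obtain integers $n_j$ with
\[
\E_{y\in[Y]}\E_{v\in[N']}\prod_{j=1}^{2^k}h(y+p(n_j+jv))\ge\delta'/2 .
\]
Write $p(n_j+jv)=cj^dv^d+\sum_{i<d}c_{ji}v^i$. The $c_{ji}$ may be large, so we lift to a lattice $\ZZ^D$ with basis $\mathbf e_0$ and $\mathbf e_{ji}$, $1\le j\le2^k$, $1\le i<d$. Let $\pi\colon\ZZ^D\to\ZZ$ be linear with $\pi(\mathbf e_0)=1$ and $\pi(\mathbf e_{ji})=c_{ji}$. Put
\[
\mathbf P_j(v)=cj^dv^d\mathbf e_0+\sum_{1\le i<d}v^i\mathbf e_{ji},\qquad f_0=1_{[Y]^D},\qquad f_j=1_{[Y']^D}\,h(\pi(\cdot)+c_{j0}),
\]
where $Y'$ is a large constant multiple of $Y$. Theorem \ref{KKL} applies, and all the vectors $\boldsymbol\beta$ are bounded non-zero multiples of $\mathbf e_0$.

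Restricting to a line parallel to $\mathbf e_0$, we find $b$ such that $1_{[Y']}h(\cdot+b)$ has box norm to the power $2^t$ at least $\delta^{O(1)}Y$, along progressions of bounded step and length $\gtrsim\delta^{O(1)}Y$. Since $t\ge2$, positivity lets us enlarge these progressions, one at a time, to intervals of length comparable to $Y$, at a cost of $\delta^{O(1)}$. So this function has $U^t[Y']$ norm $\gtrsim\delta^{O(1)}$. It is a sum of $O(1)$ translates of restrictions of $h$ to subintervals of $I^*$, and the lemma follows.
\end{proof}

The next lemma is an instance of the Hahn--Banach method of \cite{Gow}.

\begin{lem}\label{HB}
Let $f\colon I^*\to[-1,1]$ and let $N$ exceed a suitable tame bound. There are a tame number of tame nilsequences $\phi_i=F_i(g_i(\cdot))$ with values in $[-1,1]$, and reals $c_i$ with $\sum_i|c_i|$ tame, such that $\|f-\sum_ic_i\phi_i\|_*\lesssim e^{-m}$.
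\end{lem}

\begin{proof}
Let $\langle\cdot,\cdot\rangle$ be the normalized inner product on $I^*$. Then $\|h\|_*=\max_{w\in\mathcal D}\langle h,w\rangle$, where $\mathcal D$ is the compact convex set of functions
\[
w(u)=C_0\,\E_{n\in[N]}1_I(u-p(n))\,\psi_{u-p(n)}(n),\qquad\psi_y\in\W .
\]
They are bounded by $C_0$. If $\langle f,w\rangle\ge e^{-m}$, then $\|w\|_*\ge\langle w,w\rangle\ge e^{-2m}$. By Lemma \ref{control} and Theorem \ref{inverse}(1), such a $w$ satisfies $\langle\phi,w\rangle\ge C_0/M$ for some $\phi\in\mathcal A$. Here $M$ is tame, and $\mathcal A$ is the symmetric set of all real $1$-bounded nilsequences obeying a certain tame bound. Hence
\[
\langle f,w\rangle-M\sup_{\phi\in\mathcal A}\langle\phi,w\rangle\le e^{-m}\qquad\text{for all }w\in\mathcal D .
\]
By the minimax theorem, $\|f-f_0\|_*\le2e^{-m}$ for some $f_0$ in the convex hull of $M\mathcal A$. Sampling $\lceil M^2e^{2m}\rceil$ terms of $f_0$ at random approximates it within $e^{-m}$ in $L^1(I^*)$.
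\end{proof}

\subsection{A factorization lemma}
Let $G'/\Gamma'$ be a tame nilmanifold. We call a sequence in $G\times G'$ {\bf admissible} if it has the form $(g(n),g'(p(n)))$, where $g$ and $g'$ are polynomial sequences. Admissible sequences form a group. They are polynomial sequences for the filtration $G_a\times G'_{\lceil a/d\rceil}$.

For $a=dk+i$ with $0\le i<d$, put $b_a(n)=n^ip(n)^k$. This polynomial has degree $a$. A sequence $h$ is admissible exactly when
\begin{equation}\label{adm}
\log h(n)=\sum_ab_a(n)X_a,\qquad X_a\in V_a:=
\begin{cases}\mathfrak g_a\oplus\mathfrak g'_{a/d}&\text{if }d\mid a,\\ \mathfrak g_a\oplus0&\text{if }d\nmid a.\end{cases}
\end{equation}
We call $h$ {\bf smooth} if all $N^a|X_a|$ are tame, and {\bf rational} if the $X_a$ have a common tame denominator. Both properties are preserved under products. A smooth sequence has tame size on $[N]$ and moves by at most $\text{tame}/N$ in each step. If $h$ is rational and $q$ is tame, then $h(n)\Gamma_q$ has a tame period.

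Let $H$ be a tame normal subgroup of a tame group $L$, and let $\Phi$ be a tame function on $L$. For $x\in L$ the function $z\mapsto\Phi(zx)$ on $H$ is right invariant under a lattice. We write $\E_{z\in H}\Phi(zx)$ for its mean, which is the limit of its averages along a F\o lner sequence.

\begin{lem}\label{factor}
Let $H\lhd L\le G\times G'$ be tame, and let $\Phi$ be a tame function on $L$ with $\E_{z\in H}\Phi(zx)=0$ for all $x\in L$. Let $h$ be an admissible sequence in $L$, and let $N$ exceed a suitable tame bound. Suppose that $|\E_{n\in P}\Phi(h(n))|\ge1/\text{\rm tame}$ for a progression $P\subset[N]$ of length at least $N/\text{\rm tame}$.

Then $h=\ep h'\gamma$, where $\ep,h',\gamma$ are admissible sequences in $L$, $\ep$ is smooth, $\gamma$ is rational, and $h'$ takes values in a tame subgroup of $L$ that does not contain $H$.
\end{lem}

\begin{proof}
We use induction on $j=O(1)$, assuming that $\Phi$ is invariant under $L_{(j+1)}$. If $j=0$ then $\Phi$ is constant, hence zero, and the hypothesis cannot hold.

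Let $j\ge1$. By the pigeonhole principle we may replace $\Phi$ by one of its Fourier components $\Phi_\xi$ along $L_{(j)}$. This still has mean zero along $H$, because $L_{(j)}$ is central modulo $L_{(j+1)}$. If $\xi=0$ we are done by induction. Otherwise apply Theorem \ref{leng} along $P$, and let $\eta=(\eta_i)_i$ and $L'=\ker\eta$. We view $\eta$ as a linear map on $\mathfrak l$. Undo the parametrization of $P$ and pass to the basis $b_a$. In the notation of \eqref{adm} we get
\[
\eta(X_a)=\sigma_a+\tau_a ,
\]
where $N^a|\sigma_a|$ is tame and $\tau_a$ has a tame denominator. For $a=0$ this is trivial.

Let $\rho_a$ be a rational linear map of tame height into $V_a\cap\mathfrak l$ with $\eta\rho_a\eta=\eta$ on $V_a\cap\mathfrak l$. Put
\[
\ep=\exp\Big(\sum_ab_a\rho_a(\sigma_a)\Big),\qquad\gamma=\exp\Big(\sum_ab_a\rho_a(\tau_a)\Big),\qquad h'=\ep^{-1}h\gamma^{-1}.
\]
These are admissible sequences in $L$, $\ep$ is smooth, $\gamma$ is rational, and $\eta\circ h'=0$. If $H\not\subset L'$, we are done.

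Suppose that $H\subset L'$. Partition $P$ into progressions of length at least $N/\text{tame}$ on which $\ep$ is almost constant and $\gamma$ is constant modulo the lattice of $\Phi$. On one of them $\Phi'(h'(n))$ has average at least $1/\text{tame}$ in modulus, where
\[
\Phi'(x)=\Phi(\ep_0x\gamma_0),\qquad x\in L'.
\]
Here $\ep_0,\gamma_0\in L$ have tame size and $\log\gamma_0$ has a tame denominator, so $\Phi'$ is tame. It has mean zero along $H$, since $H$ is normal in $L$. It is invariant under $L'_{(j)}$, since $\xi$ vanishes there. Apply the induction hypothesis to $\Phi'$ and $h'$, and combine the two factorizations.
\end{proof}

\subsection{Proof of Proposition \ref{list}}
We first treat $y\in I$. Let $\phi_i=F_i(g_i(\cdot))$ and $c_i$ be given by Lemma \ref{HB}, and let $M\ge\sum|c_i|$ be tame. Denote by $G^{(i)}$ the group that carries $\phi_i$. For a tuple $\beta$ of indices let $G^\beta$ be the product of the corresponding groups, and let $g_\beta=(g_i)_{i\in\beta}$.

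\medskip
\noindent{\bf Step 1: Averaging along a subgroup.}
Fix $y\in I$ and $\psi(n)=F(g(n))$. We construct a tuple $\beta$, a tame subgroup $L\le G\times G^\beta$, and a factorization into admissible sequences
\begin{equation}\label{fac}
\big(g(n),g_\beta(y+p(n))\big)=\ep(n)h(n)\gamma(n),
\end{equation}
where $\ep$ is smooth, $\gamma$ is rational and $h$ takes values in $L$. We write $h(n)=(h_1(n),h_2(y+p(n)))$, and likewise for $\ep$ and $\gamma$. The group $H=L\cap(G\times\{1\})$ is normal in $L$. Put
\[
\bar\psi(n)=\E_{z\in H}F\big(\ep_1(n)\,z\,h_1(n)\gamma_1(n)\big).
\]
Then $\bar\psi\in\W$. We claim that we can arrange that
\begin{equation}\label{orth}
\big|\E_{n\in[N]}(\psi-\bar\psi)(n)\,\phi_i(y+p(n))\big|\le e^{-m}/M\qquad\text{for all }i .
\end{equation}

Start with $\beta$ empty, $L=G$ and $\ep=\gamma=1$. Suppose that \eqref{orth} fails for some $i$. Pass to a progression of length at least $N/\text{tame}$ on which the correlation persists, $\ep_1$ is close to a constant $\ep_0$, and $\gamma_1(n)\Gamma=\gamma_0\Gamma$. The function
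\[
\big((x_1,x_2),x'\big)\longmapsto\Big(F(\ep_0x_1\gamma_0)-\E_{z\in H}F(\ep_0zx_1\gamma_0)\Big)F_i(x')
\]
on $L\times G^{(i)}$ is tame and has mean zero along $H$. Apply Lemma \ref{factor} to this function and to the sequence $(h(n),g_i(y+p(n)))$. We obtain \eqref{fac} for the tuple $(\beta,i)$, with a subgroup of $L\times G^{(i)}$ that does not contain $H$. The new $H$ is therefore a proper connected subgroup of the old one. So the process stops after at most $\dim G=O(1)$ rounds, and all bounds remain tame. This proves the claim.

Let $f'=f-\sum c_i\phi_i$. Since $\psi,\bar\psi\in\W$, \eqref{orth} gives
\begin{equation}\label{replace}
\big|\E_{n\in[N]}(\psi-\bar\psi)(n)f(y+p(n))\big|\le2M_Nf'(y)+e^{-m}.
\end{equation}

\medskip
\noindent{\bf Step 2: The new weight is a function of $y+p(n)$.}
Expand $\log h$ as in \eqref{adm}. All the $X_a$ lie in $\mathfrak l$, so those with $d\nmid a$ lie in the Lie algebra of $H$. Define $h_0$ by
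\[
\big(h_0(u),h_2(u)\big)=\exp\Big(\sum_k(u-y)^kX_{dk}\Big)\in L .
\]
Then $h_1(n)\in Hh_0(y+p(n))$. Choose a point $n_J$ in each $J\in\J$ and put
\[
\tilde\psi_J(n,u)=\E_{z\in H}F\big(\ep_1(n_J)\,z\,h_0(u)\gamma_1(n)\big).
\]
These functions have a common tame period in $n$. If the tame number $|\J|$ is large enough, then
\begin{equation}\label{freeze}
|\bar\psi(n)-\tilde\psi_J(n,y+p(n))|\le e^{-m}\qquad\text{for }n\in J .
\end{equation}
The first component of $X_{dk}$ lies in $\mathfrak g_{dk}$. Hence $n\mapsto h_0(y'+p(n))$ is a polynomial sequence in $G$ for \emph{every} integer $y'$. Therefore
\begin{equation}\label{closed}
\big(n\mapsto\tilde\psi_J(n,y'+p(n))\big)\in\W\qquad\text{for every }y'\in\ZZ .
\end{equation}

\medskip
\noindent{\bf Step 3: There are few essentially different weights.}
Let $L_2$ be the projection of $L$ to $G^\beta$, so that $L_2\cong L/H$. For $(x_1,x_2)\in L$ the quantity $\E_{z\in H}F(\ep_1(n_J)zx_1\gamma_1(n))$ depends only on $x_2$. Call it $\Phi_{J,n}(x_2)$. Using a rational linear section $\mathfrak l_2\to\mathfrak l$ of tame height, we see that $\Phi_{J,n}$ is a tame function on $L_2$. It is right invariant under $L_2\cap\Gamma_{q'}$, where the tame integer $q'$ depends only on $\beta$, $L$ and the denominator $q$ of $\gamma$. Moreover,
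\[
\tilde\psi_J(n,u)=\Phi_{J,n}(h_2(u)),\qquad h_2(u)=\ep_2(u)^{-1}g_\beta(u)\gamma_2(u)^{-1}.
\]
The last identity holds for all $u$, since it is a polynomial identity that holds at infinitely many points. As $|y|\le N^d$, the coefficient of $u^k$ in $\log\ep_2(u)$ is at most $\text{tame}\cdot N^{-dk}$.

To the pair $(y,g)$ we attach the following data:
\begin{itemize}
\item $\beta$, $L$ and $q$;
\item the coefficients of $\log\gamma_1(n)$ and $\log\gamma_2(u)$, modulo a sufficiently divisible tame integer that depends on $\beta,L,q$;
\item the coefficients of $\log\ep_1$ as a polynomial in $n/N$, and of $\log\ep_2$ as a polynomial in $u/N^d$, rounded to a sufficiently small accuracy $1/\text{tame}$.
\end{itemize}
The number of possible data is tame. Suppose that a second pair has the same data, and mark its objects by a star. For $u\in I^*$ we have $h_2(u)=\theta\,h_2^*(u)\lambda$, where $\theta=\ep_2(u)^{-1}\ep_2^*(u)$ is very close to $1$ and $\lambda=\gamma_2^*(u)\gamma_2(u)^{-1}\in\Gamma_{q'}$.

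Write $h_2(u)=x\lambda_1$ and $h_2^*(u)=x^*\lambda_2$, with $x,x^*\in L_2$ of tame size and $\lambda_1,\lambda_2\in L_2\cap\Gamma_{q'}$. The lattice point $\lambda_2\lambda\lambda_1^{-1}=(x^*)^{-1}\theta^{-1}x$ is very close to $(x^*)^{-1}x\in L_2$. Since $\mathfrak l_2$ is cut out by integer equations with tame coefficients, this lattice point lies in $L_2$. So $\lambda$ and $\theta$ lie in $L_2$. As $\Phi_{J,n}$ is tame and uniformly close to $\Phi^*_{J,n}$, we conclude that
\[
|\tilde\psi_J(n,u)-\tilde\psi^*_J(n,u)|\le e^{-m}\qquad(J\in\J,\ n\in\ZZ,\ u\in I^*).
\]

Choose one pair for each set of data that occurs, and list the tuples $(\pm\tilde\psi_J(n,u)f(u))_{J\in\J}$. By \eqref{replace} and \eqref{freeze}, for every $y\in I$ one of these tuples $(\Psi_J)$ satisfies
\begin{equation}\label{local}
M_Nf(y)\le\E_{J\in\J}A_J\Psi_J(y)+2M_Nf'(y)+O(e^{-m}).
\end{equation}

\medskip
\noindent{\bf Step 4: Gluing.}
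Carry out this construction on every interval $I+jN^d$, with the same partition $\J$. When $j$ runs over a residue class modulo $C_0$, the intervals $I^*+jN^d$ tile $\ZZ$. Fix such a class, a tame period $q$ and an index $i$. For $u$ in a tile, let $\Psi_J(n,u)$ be given by the $i$-th tuple of period $q$ in the list of that tile, or by $0$ if there is none. This produces a tame number of tuples, and they satisfy (1). Property (2) follows from \eqref{local} and $\|f'\|_*\lesssim e^{-m}$. By \eqref{closed}, the inequality in (3) holds whenever $y+p([K])$ lies in a single tile. This fails on a set of density $O(K^d/N^d)=O(1/K)$. \qed

\section{Maxima under limited independence}\label{s4}

In this section $\Omega=\prod_{\pi\in\Pi}\Omega_\pi$ is a finite product of finite sets, and $\mu$ is its uniform measure. Norms are taken in $L^j(\mu)$ unless stated otherwise, and constants are absolute. We fix an even integer $r\ge20$.

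A {\bf cell} is a subset of $\Omega$ obtained by fixing the coordinates in a set $S\subset\Pi$. We call $S$ its support and $|S|$ its width. Let $E_\pi$ denote averaging in the coordinate $\pi$, and put $D_S=\prod_{\pi\in S}(1-E_\pi)$. Every function has an orthogonal decomposition $h=\sum_Sh_S$, where $h_S=D_S\prod_{\pi\notin S}E_\pi h$. We write $h^{=j}=\sum_{|S|=j}h_S$, and we say that $h$ has degree at most $k$ if $h^{=j}=0$ for $j>k$. For a measure $\rho$ we write $\rho^{=j}=(d\rho/d\mu)^{=j}$.

The first two lemmas are versions of the hypercontractive and level inequalities for global functions of Keevash, Lifshitz, Long and Minzer \cite{KLLM} and of Keller, Lifshitz and Marcus \cite{KLM}. We need the second under limited independence, so we include the proofs.

\begin{lem}\label{hyper}
For real $h$, let $\|D_Sh(a_S,\cdot)\|_2$ be the norm of $D_Sh$ with the coordinates in $S$ fixed to $a_S$. Then
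\[
\Big\|\sum_Sr^{-|S|}h_S\Big\|_r^r\le\sum_S\E_{a_S}\|D_Sh(a_S,\cdot)\|_2^r .
\]
\end{lem}

\begin{proof}
Let $v$ be a vector and let $X$ be a random vector of mean zero in a real Hilbert space. Expand $\|v+X/r\|^r$. The term linear in $X$ has mean zero. For $j\geq2$ the terms of order $j$ contribute at most $\binom rjr^{-j}\|v\|^{r-j}\|X\|^j\le(\|v\|^{r-2}\|X\|^2+\|X\|^r)/j!$. Hence
\[
\E\|v+X/r\|^r\le\big(\|v\|^2+\E\|X\|^2\big)^{r/2}+\E\|X\|^r .
\]
Now use induction on $|\Pi|$. Fix one coordinate $a_\pi$, and apply the induction hypothesis to $E_\pi h+(1-E_\pi)h/r$ in the other coordinates. Then average over $a_\pi$. For each $S\not\ni\pi$ and each $a_S$, use the last inequality with $v=E_\pi D_Sh(a_S,\cdot)$ and $X=D_{S\cup\{\pi\}}h(a_S,a_\pi,\cdot)$. Its two terms give the summands for $S$ and for $S\cup\{\pi\}$.
\end{proof}

\begin{lem}\label{level}
Let $\nu$ be $rj$-wise uniform, and let $\rho$ be a measure with $0\le\rho\le e^r\nu$. Suppose that $\rho(C)\le r^{2w}\mu(C)$ for every cell $C$ of width $w$, $0\le w\le j$. Then $\|\rho^{=j}\|_2\le(2r^2)^j$.
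\end{lem}

\begin{proof}
We use induction on $j$. The case $j=0$ says that $\rho(\Omega)\le1$. Let $j\geq1$, $h=\rho^{=j}$ and $1\le|S|=w\le j$. Then
\[
D_Sh(a_S,\cdot)=\sum_{S'\subset S}(-1)^{|S\setminus S'|}\rho_{S'}^{=j-w},
\]
where $\rho_{S'}$ is the projection of $1_C\rho/\mu(C)$ to the coordinates outside $S$, and $C$ is the cell defined by $a_{S'}$. The measure $r^{-2w}\rho_{S'}$ satisfies the hypotheses for $j-w$, with the projection of $\nu(\cdot\,|C)$ in place of $\nu$. Thus $\|D_Sh(a_S,\cdot)\|_2\le2^wr^{2w}(2r^2)^{j-w}=(2r^2)^j$.

Suppose that $\|h\|_2>(2r^2)^j$. Then $\|D_Sh(a_S,\cdot)\|_2\le\|h\|_2$ for all $S$ and $a_S$. Since $\sum_S\|D_Sh\|_2^2=2^j\|h\|_2^2$, Lemma \ref{hyper} gives $\|h\|_r\le(2r)^j\|h\|_2$. The function $h^r$ has degree at most $rj$, so it has the same integral for $\nu$ and $\mu$. Therefore
\[
\|h\|_2^2=\int h\,d\rho\le\Big(e^r\int h^r\,d\nu\Big)^{1/r}=e\|h\|_r\le e(2r)^j\|h\|_2 ,
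\]
which is a contradiction.
\end{proof}

\begin{de}
Let $k\ge4r$ be an integer. A real function $B$ on $\Omega$ of degree at most $k$ is {\bf regular} if there is $S_0\subset\Pi$ with $|S_0|\le k/4$ and with the following property. For every cell $C$ of width at most $k/2$ whose support contains $S_0$,
\[
|\E_CB|\le3\qquad\text{and}\qquad\|(B|_C)^{=j}\|_2\le r^{-4j}\quad\text{for all }j\ge1 .
\]
Here $B|_C$ is regarded as a function of the remaining coordinates.
\end{de}

\begin{thm}\label{transfer}
There is a constant $C_1$ such that the following holds. Suppose that $|\Pi|$ and all $|\Omega_\pi|$ are at most $2^{k^2}$, and let $\lambda$ be $k^{C_1}$-wise uniform. Let $B_1,\dots,B_n$ be regular, with $n\le e^{r/4}$. Then for every $1$-Lipschitz function $\chi\colon\R\to\R$,
\[
\Big|\int\chi\big(\max_iB_i\big)\,d\lambda-\int\chi\big(\max_iB_i\big)\,d\mu\Big|\lesssim\frac1r .
\]
\end{thm}

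\begin{proof}
Put $\nu=(\lambda+\mu)/2$, and write $\nu_C,\mu_C$ for the measures conditioned on a cell $C$. The greedy selection in Step 1 is the one used for spread approximations, see \cite{KZ}.

\medskip
\noindent{\bf Step 1: Exceptional subcells.}
Fix $B=B_i$ and a cell $C$ as in the definition of regularity. Let $E$ be a subset of $\{a\in C:B(a)>\E_CB+1/r\}$ with $\nu_C(E)\ge e^{-r}$, and let $\rho=\nu(\cdot\,|E)$. We claim that there is a subcell $C'\subset C$, fixing $w$ further coordinates with $1\le w\le k$, such that
\begin{equation}\label{boost}
\rho(C')>r^{2w}\mu_C(C').
\end{equation}
Otherwise Lemma \ref{level}, applied inside $C$, would give
\[
\int B\,d\rho-\E_CB\le\sum_{j\ge1}(2r^2)^jr^{-4j}<1/r ,
\]
which is false. Since $\rho(C')\le e^r\mu_C(C')$, \eqref{boost} forces $w\le r$.

Start with the whole set $\{a\in C: B(a)>\E_CB+1/r\}$. Remove $C'$ from it, and repeat until the rest has $\nu_C$-measure less than $e^{-r}$. Each removal multiplies the measure by $1-\rho(C')$, so the successive values $\rho(C')$ have sum at most $r+1$. Do the same for $\{a\in C:B(a)<\E_CB-1/r\}$, and call all the selected subcells the \emph{children} of $C$. By \eqref{boost},
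\begin{equation}\label{children}
\sum_{C'}e^{w}\mu_C(C')\le\frac e{r^2}\cdot2(r+1)\le\frac12 .
\end{equation}
Let $C^\circ$ be $C$ with its children removed. Then $|B-\E_CB|\le1/r$ on $C^\circ$, outside a set of $\nu$-measure at most $2e^{-r}\mu(C)$.

\medskip
\noindent{\bf Step 2: A forest of cells.}
Take the cells with support $S_0$ as roots. Let $w(C)$ be the width of $C$ minus $|S_0|$. A node $C$ is \emph{active} if $w(C)\le r$. Active nodes have width at most $k/2$, and we give each of them its children. By \eqref{children}, the sum of $e^{w(C)}\mu(C)$ over all nodes is at most $2$. Hence the inactive nodes have total $\nu$-measure at most $2e^{-r}$, and the exceptional sets from Step 1 have total $\nu$-measure at most $4e^{-r}$. Every other point $a$ lies in $C^\circ$ for some active $C$, and satisfies $|B(a)-\E_CB|\le1/r$ for every such $C$.

Define $\Theta(a)\in[-3,3]$ as the largest value of $\E_CB_i$ over all $i$ and all active nodes $C$ of $B_i$ with $a\in C^\circ$. If there is no such node, put $\Theta(a)=-3$. Then $|\max_iB_i-\Theta|\le1/r$ outside a set of $\nu$-measure at most $6ne^{-r}$. Regularity gives $\|B_i\|_{L^2(\nu)}=\|B_i\|_2\le4$. So by the Cauchy--Schwarz inequality
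\[
\|\max_iB_i-\Theta\|_{L^1(\nu)}\le1/r+7\sqrt n\,\sqrt{6ne^{-r}}\lesssim1/r .
\]
It remains to show that $|\lambda(\Theta>t)-\mu(\Theta>t)|\lesssim1/r$ for $-3\le t\le3$.

\medskip
\noindent{\bf Step 3: Circuits.}
The set $\{\Theta>t\}$ is a union of sets $C^\circ$. Each $C^\circ$ is an intersection of cells and complements of cells of width at most $k$, and there are $2^{O(k^3)}$ such cells.

Identify $\Omega_\pi$ with $\{0,\dots,|\Omega_\pi|-1\}$. Encode $a_\pi$ by the first $k^3$ binary digits of $(a_\pi+u_\pi)/|\Omega_\pi|$, where the $u_\pi$ are independent and uniform in $[0,1)$. Under $\mu$ the resulting bits are uniform, and under $\lambda$ they are $k^{C_1}$-wise uniform. In both cases they determine every $a_\pi$, except with probability at most $2^{2k^2-k^3}$. Any function of $k^3$ bits is computed by a circuit of depth $O(1)$ and size $2^{O(k^3)}$. So, outside that exceptional event, $\{\Theta>t\}$ is computed from the bits by a circuit of depth $O(1)$ and size $2^{O(k^3)}$. Theorem \ref{brav} with $\delta=1/r$ completes the proof.
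\end{proof}

\section{Proof of Theorem \ref{thm-A}}\label{s5}

We return to the notation of Section \ref{s3}. Below, $\E_{t\in J}$ denotes an average over a real variable. For $Q\in\N$ put
\[
P_{N,Q}h(y)=\E_{t\in(0,N]}\,h\big(y+Q\lceil ct^d/Q\rceil\big).
\]
The distribution of $\lceil ct^d/Q\rceil$ is non-increasing on the positive integers. This has two consequences. First, $P_{N,Q}h$ is a convex combination of the averages $\E_{j\in[Y]}h(\cdot+Qj)$, $Y\in\N$. Second, for $|h|\le1$,
\begin{equation}\label{shift}
|P_{N,Q}h(y+z)-P_{N,Q}h(y)|\le2|z|^{1/d}/N\qquad\text{whenever }Q\mid z .
\end{equation}

\subsection{The circle method}
Let $K$ be a large integer. Let $\RR\subset\Q/\ZZ$ be a symmetric set of fractions with denominators at most $K^{1/100}$. Let $\Psi\colon\ZZ^2\to[-1,1]$ be periodic in the first variable. For $x,a\in\ZZ$ put
\begin{equation}\label{B}
B_\Psi(x,a)=\sum_{\theta\in\RR}\E_n\E_u\,\Psi(n,u)\,e\big(\theta(a+p(n)-u)\big).
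\end{equation}
Here $\E_n$ is the mean of a periodic sequence. The variable $u$ equals $x+\lceil ct^d\rceil+w$, where $t\in(0,K]$ and $w\in[\lfloor\sqrt K\rfloor]$ are uniform and independent. The function $B_\Psi$ is real, and the average over $w$ gives
\begin{equation}\label{slow}
|B_\Psi(x+1,a)-B_\Psi(x,a)|\lesssim|\RR|K^{-1/2}\le K^{-1/3}.
\end{equation}

\begin{lem}\label{circle}
Let $\Delta\ge2$, and suppose that $\RR$ contains all fractions with denominator at most $R=\Delta^{C}$, where $C$ is a large constant. Let $\Psi$ have period $q\le\Delta$. Let $N\ge K^2$, and let $J\subset(0,N]$ be an interval of length at least $N/\Delta$. Then, as functions of $y$,
\begin{align}
\big\|A_J\Psi(y)-\E_{t\in J}B_\Psi(y+\lceil ct^d\rceil,y)\big\|_2&\lesssim1/\Delta,\label{c1}\\
\big\|A_{(0,K]}\Psi(y)-B_\Psi(y,y)\big\|_2&\lesssim1/\Delta.\label{c2}
\end{align}
\end{lem}

\begin{proof}
Write $\Psi(n,u)=\sum_{b\bmod q}1_{n\equiv b}\Psi(b,u)$. For each $b$, the two expressions in \eqref{c1} are convolutions of $\Psi(b,\cdot)$ with finitely supported kernels. Their multipliers are
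\[
\sigma(\xi)=\E_{n\in J\cap\ZZ}1_{n\equiv b}\,e(\xi p(n)),\qquad
\tilde\sigma(\xi)=\sum_{\theta\in\RR}G_b(\theta)\,\kappa_J(\xi-\theta)\,\omega(\xi-\theta),
\]
where
\[
G_b(\theta)=\E_n1_{n\equiv b}\,e(\theta p(n)),\quad
\kappa_J(\alpha)=\E_{t\in J}e(\alpha\lceil ct^d\rceil),\quad
\omega(\alpha)=\kappa_{(0,K]}(\alpha)\,\E_we(\alpha w).
\]
It suffices to show that $|\sigma-\tilde\sigma|\lesssim\Delta^{-2}$. Note that $R\le K^{1/100}$. Because of the average over $w$, the terms with $|\xi-\theta|>K^{-1/4}$ contribute $O(K^{-1/5})$ to $\tilde\sigma$. At most one other term remains.

Suppose that $|\xi-\theta|\le R/N^d$ for some $\theta\in\RR$. Splitting $n$ into residue classes gives $\sigma(\xi)=G_b(\theta)\kappa_J(\xi-\theta)+O(K^{-1/5})$. Also $\omega(\xi-\theta)=1+O(K^{-1/5})$, so we are done in this case.

Otherwise Weyl's inequality gives $|\sigma(\xi)|\le\Delta^{-2}$, provided that $C$ is large. For the remaining term of $\tilde\sigma$, van der Corput's lemma gives $|\kappa_J(\xi-\theta)|\lesssim\Delta R^{-1/d}+K^{-1/4}\lesssim\Delta^{-2}$. This proves \eqref{c1}. The proof of \eqref{c2} is the same, with $N=K$, $J=(0,K]$ and $\omega(\alpha)=\E_we(\alpha w)$.
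\end{proof}

\subsection{Comparison of two scales}

\begin{prop}\label{two}
There is a tame integer $R$ such that the following holds. If $R!$ divides $Q$, $Q\le K^{1/100}$ and $N\ge K^2$, then for every $f\colon\ZZ\to[-1,1]$,
\[
\big\|(M_Nf-P_{N,Q}M_Kf)_+\big\|_1\lesssim e^{-m}.
\]
\end{prop}

\begin{proof}
Take a tame integer $\Delta$ that exceeds $e^m$ times the product of all the tame bounds in Proposition \ref{list}. Let $R=\Delta^C$ and $\RR=Q^{-1}\ZZ/\ZZ$. Then $B_\Psi(x,a)$ has period $Q$ in $a$. Put $y_t=y+Q\lceil ct^d/Q\rceil$. By \eqref{slow},
\[
B_\Psi(y+\lceil ct^d\rceil,y)=B_\Psi(y_t,y_t)+O(K^{-1/4}).
\]
So \eqref{c1}, \eqref{c2} and Proposition \ref{list}(3) show that each $\Psi_J$ in the list satisfies
\[
\big\|\big(A_J\Psi_J(y)-\E_{t\in J}M_Kf(y_t)\big)_+\big\|_1\lesssim1/\Delta .
\]
Average over $J$, sum over $\LL$, and use Proposition \ref{list}(2).
\end{proof}

\subsection{Comparison of many scales}
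In Proposition \ref{two} the scale $K$ has to exceed $R!$. In the next proposition it only has to exceed a tame bound.

\begin{prop}\label{many}
Let $K$ exceed a suitable tame bound, let $Q\le e^m$, and let $\mathcal S$ be a set of at most $e^m$ integers $N\ge K^2$. Let $V\colon\ZZ\to[0,1]$ satisfy $|V(y+Q)-V(y)|\le K^{-1/2}$ for all $y$. Then for every $f\colon\ZZ\to[-1,1]$,
\[
\Big\|\max_{N\in\mathcal S}(M_Nf-P_{N,Q}V)_+\Big\|_1\lesssim\Big(\|(M_Kf-V)_+\|_1+\frac1m\Big)^{1/2}.
\]
\end{prop}

\begin{proof}
\noindent{\bf Step 1: Parameters.}
Apply Proposition \ref{list} to every $N\in\mathcal S$, with $2m$ in place of $m$. We obtain partitions $\J_N$ and lists $\LL_N$. Let $\Delta_0$ be a tame integer that bounds $Q$, all the periods, all $|\J_N|$, and the total number of members of all tuples. Put $\Delta=\lceil m\rceil\Delta_0$ and $R=\Delta^C$.

Next choose an even integer $r\ge\max(20,m)$ with $e^{r/4}\ge\Delta$. Put $R_0=r^{C'}$ for a large constant $C'$. Finally choose an integer $k\ge4(r+R_0+2\log_2R)$. We can take $r,k\le m^{O(1)}$. Let
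\[
\Omega=\prod_{\pi\le R\text{ prime}}\ZZ/\pi^k\ZZ .
\]
Let $\RR$ be the set of characters of $\Omega$, viewed as fractions, whose denominators involve at most $k$ primes. It contains all fractions with denominator at most $R$. Its denominators are at most $2^{k^3}$, which is tame. Thus Lemma \ref{circle} applies, and $B_\Psi(x,\cdot)$ is a function on $\Omega$ of degree at most $k$.

Let $\hat V(x,a)=V(x')$, where $x'$ is the least integer with $x'\ge x$ and $x'\equiv a\pmod Q$. This too is a function of $a\in\Omega$. We have
\[
\hat V(y,y)=V(y),\qquad\E_{t\in(0,N]}\hat V(y+\lceil ct^d\rceil,y)=P_{N,Q}V(y).
\]
Define
\begin{align*}
Z(x,a)&=\max_\Psi\,(B_\Psi-\hat V)(x,a),\\
Y(x,a)&=\max_{N\in\mathcal S}\ \max_{(\Psi_J)\in\LL_N}\E_{J\in\J_N}\E_{t\in J}\,(B_{\Psi_J}-\hat V)(x+\lceil ct^d\rceil,a),
\end{align*}
where the first maximum is over all members of all tuples. Put $\delta=\|(M_Kf-V)_+\|_1+1/m$. By Lemma \ref{circle} and Proposition \ref{list}, as functions of $y$,
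\begin{equation}\label{YZ}
\|Z(y,y)_+\|_1\lesssim\delta,\qquad
\Big\|\Big(\max_{N\in\mathcal S}(M_Nf-P_{N,Q}V)(y)-Y(y,y)\Big)_+\Big\|_1\lesssim\frac1m .
\end{equation}

\medskip
\noindent{\bf Step 2: Regularity.}
We claim that for each $x$, both $Z(x,\cdot)$ and $Y(x,\cdot)$ are maxima of regular functions. Let $\Psi$ have period $q$. Let $S_0$ consist of the primes $\pi\le R$ that are at most $R_0$ or divide $qQ$. Then $|S_0|\le k/4$. Let $C$ be a cell with support $S\supset S_0$ and $|S|\le k/2$. The function $\hat V(x,\cdot)$ is constant on $C$. For $S'\subset S$ put $Q_{S'}=\prod_{\pi\in S'}\pi^k$.

In \eqref{B} write $\theta=\theta_1+\theta_2$, where $\theta_1$ involves only primes in $S$, and $\theta_2$ involves exactly $j$ primes, none of them in $S$. The condition $\theta\in\RR$ says that $\theta_1$ involves at most $k-j$ primes. If $j\le k/2$, this is no restriction. If $j>k/2$, then by inclusion and exclusion its indicator is a signed sum of at most $3^{|S|}\le3^j$ indicators of subgroups $Q_{S'}^{-1}\ZZ/\ZZ$. Since $q$ divides $Q_S$, the Chinese remainder theorem shows that the coefficient of $e(\theta_2a)$ in $B_\Psi(x,\cdot)|_C$ is a signed sum of at most $3^j$ terms
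\begin{equation}\label{coef}
G(\theta_2)\ \E_n\E_u\,Q_{S'}1_{u\equiv a+p(n)\ (\mathrm{mod}\ Q_{S'})}\,\Psi(n,u)\,e(-\theta_2u),
\qquad G(\theta_2)=\E_ne(\theta_2p(n)).
\end{equation}
For $j\ge1$ the denominator of $\theta_2$ exceeds $R_0^j$. So Weyl's bound gives $|G(\theta_2)|\lesssim R_0^{-c'j}$ with $c'>0$ depending only on $p$.

The distribution of $u$ is a mixture of uniform distributions on intervals of length $\lfloor\sqrt K\rfloor$, and this length exceeds every tame quantity here. Hence, for fixed $n$, the measure $\E_uQ_{S'}1_{u\equiv a+p(n)}$ has mass at most $2$, and the Gram matrix of the characters $e(\theta_2u)$ for this measure has norm at most $2$. By Bessel's inequality, the second factor in \eqref{coef} has $\ell^2$ norm at most $2$ as a function of $\theta_2$. Therefore
\[
|\E_CB_\Psi(x,\cdot)|\le2,\qquad\|(B_\Psi(x,\cdot)|_C)^{=j}\|_{L^2}\lesssim(3R_0^{-c'})^j\quad(j\ge1).
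\]
The last bound is at most $r^{-4j}$ if $C'$ is large. So $(B_\Psi-\hat V)(x,\cdot)$ is regular. The members of one tuple share the set $S_0$, and regularity with a given $S_0$ is preserved by averaging. This proves the claim.

\medskip
\noindent{\bf Step 3: From intervals to $\Omega$ and back.}
Fix $x$. Let $\lambda$ be the image in $\Omega$ of the uniform measure on $I_x=x+[\lfloor K^{1/4}\rfloor]$. Let $\Lambda$ be the part of the Fourier expansion of $d\lambda/d\mu$ that comes from non-trivial characters involving at most $k^{C_1}$ primes, where $\mu$ is uniform on $\Omega$. Then $\eta=\|\Lambda\|_\infty\le\text{tame}\cdot K^{-1/4}$. As in \cite{AGM}, the probability measure $(\lambda+(\eta-\Lambda)\mu)/(1+\eta)$ is $k^{C_1}$-wise uniform and lies within $O(\eta)$ of $\lambda$ in total variation.

The functions $Y$ and $Z$ have tame bounds. By \eqref{slow} and the hypothesis on $V$, they change by $O(K^{-1/3})$ when $x$ increases by $1$. So Theorem \ref{transfer} gives
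\begin{equation}\label{decouple}
\E_{y\in I_x}\chi(Z(y,y))=\E_{a\in\Omega}\chi(Z(x,a))+O(1/m)
\end{equation}
for every $1$-Lipschitz $\chi$, and the same holds for $Y$.

Take $\chi(t)=t_+$ and average over $x$. By \eqref{YZ}, the mean of $Z_+$ over $(x,a)$ is $O(\delta)$. Now let $a$ be fixed. Directly from the definitions,
\[
Y(\cdot,a)\le\max_{N\in\mathcal S}P_{N,1}\big(Z(\cdot,a)_+\big).
\]
By the weak type maximal inequality on $\ZZ$, the pairs $(x,a)$ with $Y(x,a)>\sqrt\delta$ have density $O(\sqrt\delta)$. So the mean of $\min(Y_+,1)$ over $(x,a)$ is $O(\sqrt\delta)$. Apply \eqref{decouple} to $Y$ with $\chi(t)=\min(t_+,1)$. We get $\|\min(Y(y,y)_+,1)\|_1\lesssim\sqrt\delta$. Since $M_Nf-P_{N,Q}V\le1$, the proposition follows from \eqref{YZ}.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm-A}]
We may assume that $f$ is real and $|f|\le1$. Replacing $f$ by $f\circ T^{p(0)}$, and $(T,p)$ by $(T^{-1},-p)$ if necessary, we may assume that $p(0)=0$ and $c>0$. Put
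\[
M_Nf(x)=\sup_{\psi\in\W}\E_{n\in[N]}\psi(n)f(T^{p(n)}x),
\]
and let $P_{N,Q}$ act on functions on $X$ through $T$. There are only finitely many nilmanifolds of given degree, dimension and complexity, and Lipschitz balls are compact. So by Theorem \ref{inverse}(1) it suffices to show that $M_Nf\to0$ almost everywhere, for each fixed choice of $G/\Gamma$ and $F$. By Lemma \ref{control} and \eqref{linear} we already know that
\begin{equation}\label{mean}
\|M_Nf\|_{L^1(\mu)}\to0 .
\end{equation}

Let $i$ be large and put $K_i=2^{2^i}$. Let $R_i$ be the integer of Proposition \ref{two} for $m=10\log i$. We may take $R_i$ non-decreasing. Put $Q_i=R_i!$. Then $Q_i$ divides $Q_{i+1}$, and $\log Q_i\le\exp((\log i)^{O(1)})\le e^{\sqrt i}$. Put
\[
U_i=M_{K_i}f,\qquad P_i=P_{K_i,Q_{i-1}},\qquad V_i=P_iU_{i-1},\qquad e_i=(U_i-V_i)_+ .
\]
Apply Proposition \ref{two} to the sequences $u\mapsto f(T^ux)$ and integrate in $x$, using Birkhoff's theorem. This gives $\|e_i\|_{L^1(\mu)}\lesssim i^{-10}$.

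In the same way apply Proposition \ref{many} with $m=e^{\sqrt i}$, $K=K_i$, $Q=Q_{i-1}$ and $V=V_i$. The number $K_i$ exceeds every tame bound for large $i$, and the hypothesis on $V$ follows from \eqref{shift}. For $\mathcal S=\mathcal S_i$ take the integer parts of the terms of a geometric progression with ratio $1+1/m$ in $[K_{i+1},K_{i+2}]$. We obtain
\[
\Big\|\max_{N\in\mathcal S_i}(M_Nf-P_{N,Q_{i-1}}V_i)_+\Big\|_{L^1(\mu)}\lesssim i^{-5}.
\]
This is summable, and $|M_Nf-M_{N'}f|\lesssim|N-N'|/N$. So almost everywhere
\begin{equation}\label{limsup}
\limsup_{N\to\infty}M_Nf\le\limsup_{i\to\infty}\max_{N\in\mathcal S_i}P_{N,Q_{i-1}}V_i .
\end{equation}

Fix a large $l$. Iterating $U_j\le P_jU_{j-1}+e_j$ gives, for $i>l$,
\[
V_i\le P_i\cdots P_{l+1}U_l+\sum_{l<j<i}P_i\cdots P_{j+1}e_j .
\]
Let $j\le i$, $N\ge K_{i+1}$ and $Q\in\{Q_{j-1},Q_j\}$. We use \eqref{shift} first for $P_j$, to replace $P_{N,Q}$ by $P_{N,Q_{j-1}}$, and then for $P_{N,Q_{j-1}}$, to absorb $P_j$. This gives
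\[
\|P_{N,Q}P_j-P_{N,Q_{j-1}}\|_{L^\infty\to L^\infty}\lesssim Q_j/K_j+K_j/N\lesssim K_j^{-1/2}.
\]
Hence $P_{N,Q_{i-1}}P_i\cdots P_{j+1}$ is within $O(K_j^{-1/2})$ of $P_{N,Q_j}$. Let $\mathcal M_j$ be the ergodic maximal operator of $T^{Q_j}$. It dominates $P_{N,Q_j}$. So \eqref{limsup} yields
\[
\limsup_{N\to\infty}M_Nf\le\mathcal M_lU_l+\sum_{j>l}\mathcal M_je_j+O(K_l^{-1/2}).
\]
For $0\le h\le1$ we have $\|\mathcal M_jh\|_{L^2}\le2\|h\|_{L^2}\le2\|h\|_{L^1}^{1/2}$. Thus the right-hand side has $L^2$ norm $O(\|U_l\|_{L^1}^{1/2}+l^{-4})$. By \eqref{mean} this tends to $0$ as $l\to\infty$.
\end{proof}

\section{Proofs of Theorems \ref{thm-B} and \ref{thm-C}}\label{s6}

The deduction follows the method of Chu and Frantzikinakis \cite{CF}. Call a bounded sequence $a$ on $\ZZ$ {\bf uniform} if $\|a\|_{U^k[-N,N]}\to0$ for every $k$. In the next two lemmas $L_1,\dots,L_l$ are as in Theorem \ref{thm-B}, and constants may depend on them.

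\begin{lem}\label{gvn}
Let $a_1,\dots,a_l$ be bounded sequences, one of which is uniform, and let $\psi$ be a nilsequence on $\ZZ^s$. Then $\E_{\mathbf n\in[N]^s}\psi(\mathbf n)\prod_ja_j(L_j(\mathbf n))\to0$.
\end{lem}

\begin{proof}
We may assume that $a_1$ is uniform and that $\psi=F(g(\cdot))$ with $F$ Lipschitz. Suppose that the average is $\gtrsim1$ in modulus for infinitely many $N$. For $j\ge2$ choose $\mathbf v_j\in\ZZ^s$ with $L_j(\mathbf v_j)=0$ and $c_j=L_1(\mathbf v_j)\ne0$. Put $\Phi=1_{[N]^s}\,\psi\cdot(a_1\circ L_1)$. After $l-1$ applications of the Cauchy--Schwarz inequality we get
\[
\E_{|h_2|,\dots,|h_l|\le N}\Big|\E_{\mathbf n\in[N]^s}\Delta_{h_2\mathbf v_2}\cdots\Delta_{h_l\mathbf v_l}\Phi(\mathbf n)\Big|\gtrsim1 .
\]
Split $[N]^s$ into lines parallel to a coordinate axis on which $L_1$ does not vanish. On each line $\Delta_{h_2\mathbf v_2}\cdots\Delta_{h_l\mathbf v_l}\psi$ is a nilsequence given by a fixed function on a fixed nilmanifold.

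Let $a=a_11_{[-CN,CN]}$ with $C$ large. For $\gtrsim N^{l-1}$ choices of $(h_j)$, the sequence $\Delta_{c_2h_2}\cdots\Delta_{c_lh_l}a$ correlates with such a nilsequence along a progression of bounded step and length $\gtrsim N$. By Theorem \ref{inverse}(2), its $U^k[-CN,CN]$ norm is $\gtrsim1$ for a fixed $k$. Summing over $(h_j)$ gives $\|a_1\|_{U^{k+l-1}[-CN,CN]}\gtrsim1$, a contradiction.
\end{proof}

For $1\le t<\infty$ put $\|a\|_{(t)}=\limsup_N(\E_{|n|\le N}|a(n)|^t)^{1/t}$.

\begin{lem}\label{holder}
If $1\le t_j<\infty$ and $\sum_j1/t_j\le2$, then
\[
\limsup_{N\to\infty}\E_{\mathbf n\in[N]^s}\prod_j|a_j(L_j(\mathbf n))|\lesssim\prod_j\|a_j\|_{(t_j)}
\]
whenever the seminorms on the right are finite.
\end{lem}

\begin{proof}
We show that $\E_{\mathbf n\in[N]^s}\prod_j|a_j(L_j(\mathbf n))|\lesssim\prod_j\|a_j\|_{L^{t_j}[-CN,CN]}$, with normalized norms. This is clear if at most two of the exponents equal $1$ and the others equal $\infty$, because any two of the forms are linearly independent. These cases are the vertices of the polytope $\{0\le1/t_j\le1,\ \sum1/t_j\le2\}$. The general case follows by H\"older's inequality.
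\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-B}]
Factors with constant $p_j$ can be omitted. Choose $1\le t_j<q_j$ with $\sum1/t_j\le2$. Fix $j$ and $i\geq1$. We truncate $f_j$, split off its conditional expectation on $\Z_\infty(T_j)$, approximate that by a conditional expectation on some $\Z_k(T_j)$, and apply Proposition \ref{CFH}. This gives
\[
f_j=f^{\rm nil}_{j,i}+f^{\rm unif}_{j,i}+f^{\rm err}_{j,i}.
\]
The first two functions are bounded. Almost every orbit of $f^{\rm nil}_{j,i}$ is a nilsequence, $\E(f^{\rm unif}_{j,i}|\Z_\infty(T_j))=0$, and $\|f^{\rm err}_{j,i}\|_{L^{t_j}}\le2^{-i}$. Evaluating at $T_j^{p_j(n)}x$, we obtain sequences $a_j=a^{\rm nil}_{j,i}+a^{\rm unif}_{j,i}+a^{\rm err}_{j,i}$ on $\ZZ$. For almost every $x$ they have the following properties.
\begin{itemize}
\item Every $a^{\rm nil}_{j,i}$ is a nilsequence.
\item Every $a^{\rm unif}_{j,i}$ is uniform. This is Theorem \ref{thm-A} for the polynomials $p_j(n)$ and $p_j(-n)$.
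\item The numbers $\|a^{\rm err}_{j,i}\|_{(t_j)}$ are finite and tend to $0$ as $i\to\infty$. Indeed, $|f^{\rm err}_{j,i}|^{t_j}\in L^{q_j/t_j}$ and $q_j/t_j>1$. So by Bourgain's theorem \cite{Bou} the limsup defining this seminorm is a limit, and $\int\|a^{\rm err}_{j,i}\|_{(t_j)}^{t_j}\,d\mu\le2^{-i}$.
\end{itemize}
Let $X_0$ be the set of these $x$. It does not depend on $s$, on the forms or on $\psi$.

Let $x\in X_0$, and replace each $a_j$ in \eqref{main} by $a^{\rm nil}_{j,i}+a^{\rm unif}_{j,i}$. The new averages converge: the terms with a uniform factor tend to $0$ by Lemma \ref{gvn}, and the remaining term is the average of a nilsequence. By Lemma \ref{holder}, the limsup in $N$ of the difference between the old and the new averages tends to $0$ as $i\to\infty$. Hence \eqref{main} is a Cauchy sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-C}]
Part (1) is the case $l=s=1$ of Theorem \ref{thm-B}. For (2), apply Theorem \ref{thm-B} with $\psi=1$ to the forms $m+n,\dots,m+ln$ and $am+bn$. They are non-zero and pairwise non-proportional.
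\end{proof}

\section{Counterexample for proportional forms}\label{s7}

\begin{proof}[Proof of Theorem \ref{thm-D}]
We use the construction of \cite{FLW}. Let $X=\{-1,1\}^\ZZ$ with the uniform product measure, let $T$ be the shift, and let $f(x)=x_0$. Put $c_n=(-1)^i$ for $i!\le n<(i+1)!$.

Choose $n_0$ such that $p_1$ and $p_2$ are injective on $\{n\ge n_0\}$. The two images have infinite complements in $\ZZ$. So there is a bijection $\sigma$ of $\ZZ$ with $\sigma(p_2(n))=p_1(n)$ for $n\ge n_0$. Define $(\Phi x)_j=\epsilon_jx_{\sigma(j)}$, where $\epsilon_{p_2(n)}=c_n$ for $n\ge n_0$ and $\epsilon_j=1$ for all other $j$. The map $\Phi$ is invertible and preserves the measure. Put $S=\Phi^{-1}T\Phi$ and $g=f\circ\Phi$. Then for every $x$ and every $n\ge n_0$,
\[
f(T^{p_1(n)}x)\,g(S^{p_2(n)}x)=x_{p_1(n)}\,(\Phi x)_{p_2(n)}=c_n .
\]
So the averages in the theorem equal $\E_{m,n\in[N]}c_{m+n}+o(1)$, uniformly in $x$. For $N=\lfloor(i+1)!/3\rfloor$ this is $(-1)^i+o(1)$.
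\end{proof}

\end{document}
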